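# Super-Quadratic Lower Bounds on Monotone Formulas for Majority

Claude

*Autonomous unpublished manuscript*

*Abstract*— It is shown that every monotone formula for the majority of $n$ bits has $\Omega(n^{\gamma})$ leaves, where $\gamma>2$ is an absolute constant. This improves the exponent 2 that Khrapchenko obtained in 1971. It is also shown that the shrinkage exponent of monotone formulas is strictly larger than 2, the value for De Morgan formulas. The main tool is pivoting on repeated variables, a technique used to analyze iterative decoders on graphs with cycles. Pivoting shows that a monotone formula with $L$ leaves has total influence $o(\sqrt L)$, and random restrictions then turn this qualitative gain into a power. Byproducts include new lower bounds for monotone depth, threshold functions and the coin problem. The constant $\gamma$ is very close to 2, and the conjectured shrinkage exponent $3.27$ is not reached.

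## I. INTRODUCTION

How many leaves does a formula of AND and OR gates need in order to compute the majority of $n$ bits? Khrapchenko [1] proved the lower bound $\Omega(n^2)$, which holds even if negations are allowed. Valiant [2] constructed monotone formulas of size $O(n^{5.3})$. Monotonicity has been used to improve the lower bound for small thresholds [3], but to our knowledge no exponent above 2 has been proved for majority. Background can be found in [4].

A closely related question concerns *shrinkage* [5]. If all but a random fraction $p$ of the variables are fixed at random, the size of a large formula drops by a factor of about $p^{\Gamma}$. For De Morgan formulas $\Gamma=2$ [6], [7]. For read-once formulas $\Gamma=\log 2/\log(\sqrt5-1)\approx3.27$ [8], [9]. The exponent of monotone formulas lies between these two numbers. It has been conjectured to equal the larger one, but it was not known to exceed the smaller one; see [8], [10], [11].

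The difficulty lies in repeated variables. The read-once analyses of [8], [9], [12] need the inputs of each gate to be independent, and a general formula offers no such independence.

Wang, Kulkarni, and Poor [13] met the same difficulty in coding theory. They regard an iterative erasure decoder as a monotone formula, in which the cycles of the Tanner graph appear as repeated variables. They then *pivot* on repeated variables so that a recursion designed for independent inputs becomes valid. We apply this idea to lower bounds on formula size, which [13] does not consider. We cut a formula into blocks and pivot on the variables that occur in several blocks. The remaining blocks are independent, and the pivoted variables are handled by induction on their number of occurrences.

The main result is that the monotone shrinkage exponent is at least some $\gamma>2$. It has three applications.

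1) Monotone formulas for majority need size $\Omega(n^\gamma)$ and depth $\gamma\log_2 n-O(1)$.
2) Monotone formulas for the $k$-th threshold function, $k\le n/2$, need size $\Omega(nk^{\gamma-1})$.
3) Monotone formulas that distinguish coins of bias $\frac12\pm\delta$ need size $\Omega(\delta^{-\gamma})$.

Several ingredients are borrowed. Cutting a formula into small pieces before restricting it is due to Impagliazzo, Meka, and Zuckerman [14]. Tal [7] combined this with Fourier tails to prove shrinkage without logarithmic losses, and Section V follows his plan. Pivoting on a subformula is the classical monotone balancing step [15]. Proposition 1 is a variant of Boppana's argument [12] with a simpler potential function. Lemma 3 is a monotone instance of the link between Fourier tails and sensitivity studied in [16].

Section II fixes the notation, and Section III states the main theorems. The influence bound is proved in Section IV and converted into shrinkage in Section V. Section VI gives further consequences, and Section VII lists what remains open. Three supporting proofs are placed in the appendices.

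## II. PRELIMINARY & FORMULATION

### A. Formula Representation

A *monotone formula* $F$ is a rooted binary tree whose internal nodes are $\wedge$ or $\vee$ gates and whose leaves carry variables or the constants $0,1$. Its *size* is the number of variable leaves. It is *read-$R$* if each variable labels at most $R$ leaves. We identify a formula with the function it computes. Propagating constants only deletes leaves, so a formula for a non-constant function may be assumed to have no constant leaves.

For a monotone function $f:\{0,1\}^n\to\{0,1\}$, let $L_+(f)$ be the least size of a monotone formula computing $f$. In particular, constant functions have $L_+=0$.

A *minterm* of $f$ is a minimal set $U$ such that setting the variables in $U$ to 1 and all others to 0 gives $f=1$. Writing $f$ as the OR of its minterms gives

$$L_+(f)\le\sum_{U\text{ minterm of }f}|U|. \tag{1}$$

The threshold function $\mathrm{Th}^n_k$ equals 1 when at least $k$ of its $n$ inputs are 1. Majority is $\mathrm{MAJ}_n=\mathrm{Th}^n_{\lceil n/2\rceil}$.

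### B. Influences & Restrictions

*1) Influences:* Unless stated otherwise, the input $x$ is uniform. Let $V(f)=\mathsf Ef\,(1-\mathsf Ef)$, $\chi_i=2x_i-1$, and $\hat f(U)=\mathsf E[f\prod_{i\in U}\chi_i]$.

The *influence* $\mathrm{Inf}_i(f)$ is the probability that flipping $x_i$ changes $f$. For monotone $f$ it equals $2\mathsf E[f\chi_i]$. Write $I_S(f)=\sum_{i\in S}\mathrm{Inf}_i(f)$, and write $I(f)$ for the sum over all variables. The following bounds are standard; see [17].

*Lemma 1:* For every monotone $f$ and every set $S$ of variables,

$$I_S(f)\le\sqrt{|S|}\qquad\text{and}\qquad I_S(f)\le5\sqrt{|S|}\;V(f)^{2/3}.$$

*Proof:* Let $Z=\sum_{i\in S}\chi_i$, so that $I_S(f)=2\mathsf E[(f-\mathsf Ef)Z]$. The first bound follows from the Cauchy–Schwarz inequality and $V(f)\le\frac14$. For the second, apply Hölder's inequality with

$$\mathsf E|f-\mathsf Ef|^{3/2}\le \mathsf E|f-\mathsf Ef|=2V(f),\qquad(\mathsf E|Z|^3)^{1/3}\le(\mathsf EZ^4)^{1/4}\le3^{1/4}\sqrt{|S|}.$$

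The resulting constant is $2\cdot2^{2/3}\cdot3^{1/4}<5$. ∎

*2) Restrictions:* A *$p$-restriction* $\rho$ treats the variables independently. Each is left free with probability $p$, and is set to 0 or to 1 with probability $(1-p)/2$ each. The restricted function is denoted by $f|_\rho$.

A $p$-restriction followed by an independent $p'$-restriction is a $pp'$-restriction. By substituting the constants into an optimal formula, we see that fixing variables never increases $L_+$, and that

$$\mathsf E\,L_+(f|_\rho)\le p\,L_+(f). \tag{2}$$

The *monotone shrinkage exponent* is the supremum of all $\Gamma$ such that $\mathsf E\,L_+(f|_\rho)=O(p^\Gamma L_+(f)+1)$ uniformly in $f$ and $p$.

## III. THE QUADRATIC BARRIER

### A. Existing Results

Only one non-elementary result is used in our proofs.

*Fact 1 (Fourier Tails [7]):* There is an absolute constant $C_0\ge1$ with the following property. If $f:\{0,1\}^n\to\{0,1\}$ has a De Morgan formula of size at most $s$, where $s\ge1$, then for all real $k\ge0$,

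$$\sum_{|U|>k}\hat f(U)^2\le C_0\exp\!\Big(-\frac{k}{C_0\sqrt s}\Big).$$

We recall the reason. By Reichardt [18], $f$ can be evaluated with bounded error using $O(\sqrt s)$ quantum queries. For each integer $j\ge1$, repetition and the polynomial method [19] then give a polynomial of degree $O(j\sqrt s)$ that is within $e^{-j}$ of $f$ at every point. By Parseval's identity, the Fourier weight of $f$ above that degree is at most $e^{-2j}$.

Fact 1 applies to parity, for which the exponent 2 is tight. It therefore cannot cross the barrier by itself.

### B. Main Results

There are absolute constants $\gamma>2$ and $C$ for which the following two theorems hold.

*Theorem 1 (Shrinkage):* For every monotone $f$, every $p\in(0,1]$, and a $p$-restriction $\rho$,

$$\mathsf E\,L_+(f|_\rho)\le C\big(p^\gamma L_+(f)+p\,L_+(f)^{1/\gamma}\big).$$

In particular, the monotone shrinkage exponent is at least $\gamma$.

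*Theorem 2 (Majority):* $L_+(\mathrm{MAJ}_n)=\Omega(n^\gamma)$.

Both theorems are proved in Section V. They rest on a bound for the total influence, which we establish first.

## IV. BOUNDING THE INFLUENCE

### A. The Block Framework

A *context* $B$ is a monotone formula with one additional unlabeled leaf, called the *hole*, which does not count toward its size. Let $B[G]$ denote the result of placing the formula $G$ in the hole. Write $B^0=B[0]$ and $B^1=B[1]$.

*Definition 1:* A *$t$-decomposition* of $F$ is a way of building the tree $F$ by the following operations:

- (a) take a formula of size at most $t$;
- (b) place a formula already built in a context of size at most $t$;
- (c) join two formulas already built by a gate.

The formulas in (a) and the contexts in (b) are the *blocks*. Each leaf of $F$ lies in exactly one block.

*Lemma 2:* Let $L\ge t\ge2$. Every monotone formula of size at most $L$ without constant leaves has a $t$-decomposition with at most $6L/t$ blocks.

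The proof is given in APPENDIX I.

### B. Three Rules for Repeated Variables

The rules below are modeled on the independent evaluation and the pivoting rule of [13]. Here they are applied to whole blocks, and they track influences rather than probabilities.

*Rule 0 — Independent Blocks*

*Proposition 1:* Suppose $F$ has a $t$-decomposition with $N$ blocks, possibly containing constants, and no variable occurs in two different blocks. Then

$$I(F)\le4N^{1/3}\sqrt t.$$

The proof is given in APPENDIX II. Variables may repeat freely inside a block. Lemma 1 alone would give $N^{1/2}\sqrt t$, and the smaller exponent of $N$ is the source of our gain.

*Rule 1 — Pivoting on a Hole*

Since $B^0\le B^1$, the identity

$$B[G]=B^0\vee(B^1\wedge G) \tag{3}$$

holds, even if $B$ and $G$ share variables. The formula $G$ appears only once on the right. Applying (3) to every context of a $t$-decomposition with $N$ blocks gives

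$$F=\Phi(g_1,\dots,g_M),\qquad M\le2N,$$

where $\Phi$ is a read-once monotone formula. Each *piece* $g_j$ is either a block of type (a), or $B^0$ or $B^1$ for a context $B$. Thus each piece has size at most $t$, and its variable leaves come from a single block.

Each piece can be replaced by an optimal formula for its restriction. Also, a change in $F$ requires a change in some piece. Hence, for every restriction $\rho$ and every set $S$,

$$L_+(F|_\rho)\le\sum_{j=1}^ML_+(g_j|_\rho),\qquad I_S(F)\le\sum_{j=1}^MI_S(g_j). \tag{4}$$

*Rule 2 — Pivoting on Variables*

Partition the variables into two sets $S$ and $T$. Conditioning on a uniform assignment $z$ to $S$ gives

$$I_T(F)=\mathsf E_z\,I(F|_{S\leftarrow z}). \tag{5}$$

To bound the influence of $T$, we may therefore treat the variables of $S$ as constants.

### C. The Influence Bound

For real $L\ge 0$, let $\iota(L)$ be the largest total influence of a monotone formula of size at most $L$. Lemma 1 gives $\iota(L)\le\sqrt L$.

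*Theorem 3:* $\iota(L)/\sqrt L\to0$ as $L\to\infty$.

*Proof:* Let $\iota_R(L)$ be the same maximum taken over read-$R$ formulas. We first prove, by induction on $R$, that $\iota_R(L)=o(\sqrt L)$ for each fixed $R$. The case $R=0$ is trivial.

Let $R\ge1$, $K\ge1$, and $L\ge2K$. Let $F$ be a non-constant read-$R$ formula of size at most $L$, with constants propagated. Take the decomposition of Lemma 2 with $t=L/K$, which has at most $6K$ blocks. Let $S$ be the set of variables that occur in two or more blocks, and let $T$ contain the others.

After any assignment to $S$, the blocks have disjoint sets of variables. By (5) and Proposition 1,

$$I_T(F)\le4(6K)^{1/3}\sqrt{L/K}\le8K^{-1/6}\sqrt L.$$

Each variable in $S$ occurs at most $R-1$ times in any one block. After any assignment to $T$, every piece is therefore a read-$(R-1)$ formula of size at most $L/K$. By (4), and by (5) with the roles of $S$ and $T$ exchanged,

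$$I_S(F)\le\sum_jI_S(g_j)\le12K\,\iota_{R-1}(L/K).$$

Adding the two bounds gives

$$\iota_R(L)\le8K^{-1/6}\sqrt L+12K\,\iota_{R-1}(L/K).$$

For fixed $K$, the last term is $o(\sqrt L)$ by the induction hypothesis. Thus $\limsup_L\iota_R(L)/\sqrt L\le8K^{-1/6}$ for every $K$, and the limit is 0.

Now let $F$ be any monotone formula of size at most $L$, and fix $R\ge1$. At most $L/R$ variables occur more than $R$ times, and by Lemma 1 their influences sum to at most $\sqrt{L/R}$. By (5), the influences of the other variables sum to at most $\iota_R(L)$. Hence $\limsup_L\iota(L)/\sqrt L\le R^{-1/2}$ for every $R$. ∎

*Remark:* The last paragraph is the step that fails for parity. Parity on $\sqrt L$ variables has a De Morgan formula of size $O(L)$ and total influence $\sqrt L$. By Lemma 1, a monotone function needs at least $L$ variables to reach that influence.

## V. FROM INFLUENCE TO SHRINKAGE

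Throughout this section, $a=1/(224C_0)$.

### A. Restricting a Single Piece

Let $g$ be a monotone formula of size at most $s$, where $s\ge1$. We regard $g$ as a function of the at most $s$ variables that occur in it. For an input $x$, define

$$D(x)=\{i:\ x_i=1,\ g(x)=1,\text{ and flipping }x_i\text{ makes }g=0\},\qquad\sigma(x)=|D(x)|.$$

Note that $\mathsf E\sigma=I(g)/2$.

*Lemma 3:* If $p=a/\sqrt s$, then $\mathsf E\,e^{28p\sigma}\le C_0+2$.

The proof is given in APPENDIX III. We use this lemma to count the minterms of a restricted piece. The count bounds the *monotone* size of the restricted function, which is needed in order to iterate.

*Proposition 2:* Let $\rho$ be a $p$-restriction with $p=a/\sqrt s$. Then

$$\mathsf E\,L_+(g|_\rho)\le C_1\big(I(g)/\sqrt s\big)^{1/4},\qquad C_1=\sqrt2\,(C_0+2)^{1/4}.$$

*Proof:* Let $q=(1-p)/2$. Write $\mathsf P_q$ and $\mathsf E_q$ for the law under which the input bits are independent and equal to 1 with probability $q$.

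Fix a nonempty set $U$. Let $x$ be obtained from $\rho$ by setting $U$ to 1 and all other free variables to 0. By monotonicity, $U$ is a minterm of $g|_\rho$ if and only if $\rho$ leaves $U$ free and $U\subseteq D(x)$. The bits of $x$ outside $U$ are independent, equal 1 with probability $q$, and do not depend on how $\rho$ treats $U$. With $r=p/q\le4p$, it follows that

$$\mathsf P(U\text{ is a minterm of }g|_\rho)=p^{|U|}\,\mathsf P_q\big(U\subseteq D(x)\mid x_U=\mathbf 1\big)=r^{|U|}\,\mathsf P_q\big(U\subseteq D(x)\big).$$

Put $Y=4p\sigma$. By (1),

$$\mathsf E\,L_+(g|_\rho)\le\mathsf E_q\sum_{U\subseteq D(x)}|U|\,r^{|U|}=\mathsf E_q\big[\sigma r(1+r)^{\sigma-1}\big]\le\mathsf E_q\big[Ye^Y\big].$$

The density of $\mathsf P_q$ with respect to the uniform law has second moment at most $(1+p^2)^s\le e^{a^2}\le2$. Two applications of the Cauchy–Schwarz inequality give

$$\mathsf E_q[Ye^Y]\le\sqrt2\,\big(\mathsf E[Y^2e^{2Y}]\big)^{1/2}\le\sqrt2\,(\mathsf EY)^{1/4}\big(\mathsf E[Y^3e^{4Y}]\big)^{1/4}.$$

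Finally, $\mathsf EY=2pI(g)\le I(g)/\sqrt s$, while $\mathsf E[Y^3e^{4Y}]\le\mathsf Ee^{7Y}\le C_0+2$ by Lemma 3. ∎

### B. A Single Restriction Step

By Theorem 3, we can fix an integer $s\ge2$ such that

$$12\,C_1\,a^{-2}\big(\iota(s)/\sqrt s\big)^{1/4}\le\tfrac1{32}. \tag{6}$$

From now on $s$ is this absolute constant. Define

$$p_0=\frac a{\sqrt s},\qquad\gamma=2+\frac{\log4}{\log(2/p_0)}>2.$$

*Proposition 3:* If $f$ is monotone with $L_+(f)\ge s$, and $\rho$ is a $p_0$-restriction, then

$$\mathsf E\,L_+(f|_\rho)\le\frac{p_0^2}{32}\,L_+(f).$$

*Proof:* Let $L=L_+(f)$. Apply Lemma 2 with $t=s$ to an optimal formula without constant leaves, and then apply Rule 1. This gives at most $12L/s=12a^{-2}p_0^2L$ pieces, each of size at most $s$. By Proposition 2, each restricted piece has expected monotone size at most $C_1(\iota(s)/\sqrt s)^{1/4}$. The claim follows from (4) and (6). ∎

Only linearity of expectation is used in this step, so different pieces may share variables arbitrarily.

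### C. Iterating the Step

*Proof of Theorem 1:* Let $L=L_+(f)$. The case $L=0$ is trivial, so assume $L\ge1$.

The definition of $\gamma$ gives $p_0^{\gamma-2}\ge(p_0/2)^{\gamma-2}=\frac14$, and hence $p_0^2/32\le p_0^\gamma$. A $p_0$-restriction therefore leaves expected size at most $p_0^\gamma L+s$. This follows from Proposition 3 when $L\ge s$, and it is trivial otherwise.

The restricted function is again monotone, so the bound can be applied repeatedly. Since $p_0^\gamma\le\frac12$, a $p_0^k$-restriction leaves expected size at most $p_0^{\gamma k}L+2s$.

For general $p$, choose $k\ge0$ with $p_0^{k+1}<p\le p_0^k$. Further restriction cannot increase the size, so

$$\mathsf E\,L_+(f|_\rho)\le p_0^{-\gamma}p^\gamma L+2s. \tag{7}$$

Put $C=p_0^{-\gamma}+2s$ and $u=pL^{1/\gamma}$. If $u\ge1$, then (7) is at most $Cp^\gamma L$. If $u<1$, regard $\rho$ as an $L^{-1/\gamma}$-restriction followed by a $u$-restriction. By (7), the first stage leaves expected size at most $C$. By (2), the second reduces this to at most $Cu$. ∎

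A single restriction with very small $p$ usually makes majority constant. For Theorem 2 we therefore rebalance the function after each step.

*Proof of Theorem 2:* Let $m(k)=L_+(\mathrm{Th}_k^{2k-1})$ and $j=\lceil p_0k/2\rceil$. Apply a $p_0$-restriction to $\mathrm{Th}_k^{2k-1}$, and let $n_0$ and $n_1$ count the variables set to 0 and to 1.

Each count has mean at most $(1-p_0)k$ and variance at most $k/2$, whereas $k-j\ge(1-p_0/2)k-1$. By Chebyshev's inequality, there is a constant $k_0\ge s$ such that for all $k>k_0$,

$$\mathsf P(n_0\le k-j\text{ and }n_1\le k-j)\ge\tfrac12.$$

On this event, we can fix more variables until exactly $k-j$ are 0 and exactly $k-j$ are 1. The resulting function is $\mathrm{Th}_j^{2j-1}$, so the restricted function has monotone size at least $m(j)$.

Since $m(k)\ge2k-1\ge s$, Proposition 3 applies and gives $\frac12m(j)\le p_0^2\,m(k)/32$. Equivalently,

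$$m(k)\ge4\,(2/p_0)^2\,m(j)=(2/p_0)^\gamma\,m(j).$$

We now show by induction that $m(k)\ge(k/k_0)^\gamma$. For $k\le k_0$, this follows from $m(k)\ge1$. For $k>k_0$, we have $p_0k/2\le j<k$, so

$$m(k)\ge(2/p_0)^\gamma(j/k_0)^\gamma\ge(k/k_0)^\gamma.$$

This proves the theorem for odd $n$. For even $n$, setting one variable of $\mathrm{MAJ}_n$ to 0 gives $\mathrm{MAJ}_{n-1}$. ∎

## VI. FURTHER GENERALIZATIONS

### A. Depth & Other Thresholds

*Corollary 1:* Every monotone circuit of fan-in two computing $\mathrm{MAJ}_n$ has depth at least $\gamma\log_2n-O(1)$.

*Proof:* A circuit of depth $d$ unfolds into a formula with at most $2^d$ leaves. ∎

*Corollary 2:* For $1\le k\le n/2$, we have $L_+(\mathrm{Th}_k^n)=\Omega(nk^{\gamma-1})$.

*Proof:* Choose $\lfloor n/(2k-1)\rfloor$ disjoint groups of $2k-1$ variables. Setting all variables outside one group to 0 leaves $\mathrm{Th}_k^{2k-1}$. Hence each group labels at least $m(k)\ge(k/k_0)^\gamma$ leaves. ∎

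This improves the bound $\Omega(nk\log(n/k))$ of [3] by a polynomial factor whenever $k\ge n^{\Omega(1)}$.

### B. The Coin Problem & Waterfall Slopes

*Corollary 3:* Let $f$ be monotone and $0<\delta\le\frac12$. If

$$\mathsf P_{1/2+\delta}(f=1)-\mathsf P_{1/2-\delta}(f=1)\ge\tfrac13,$$

then $L_+(f)=\Omega(\delta^{-\gamma})$. Moreover, every monotone $f$ satisfies $I(f)\le C\,L_+(f)^{1/\gamma}$.

*Proof:* Let $\rho$ be a $2\delta$-restriction. Setting all its free variables to 1 produces the law $\mathsf P_{1/2+\delta}$, and setting them all to 0 produces $\mathsf P_{1/2-\delta}$. The difference of the two probabilities therefore equals the probability that $f|_\rho$ is not constant, which is at most $\mathsf E\,L_+(f|_\rho)$. By Theorem 1, this is at most $C(u^\gamma+u)$ with $u=2\delta L_+(f)^{1/\gamma}$. The first claim follows.

For the second claim, divide by $2\delta$ and let $\delta\to0$. The derivative of $\mathsf P_q(f=1)$ at $q=\frac12$ is $I(f)$, by the Margulis–Russo formula [17]. ∎

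In the setting of [13], consider a decoding tree with $L$ observation leaves. Corollary 3 bounds the slope of its bit-erasure curve at erasure probability $\frac12$ by $CL^{1/\gamma}$, whatever cycles the Tanner graph contains.

## VII. CONCLUSION & FUTURE RESEARCH

Monotone formulas shrink strictly faster than De Morgan formulas, and their size for majority is super-quadratic by a polynomial factor. Pivoting supplies only an unbounded gain over $\sqrt L$ in the influence. This suffices because the restriction step loses only a constant factor and preserves monotonicity. Three questions remain.

1) We have not determined the monotone shrinkage exponent. The range that remains is $(2,\,3.27\ldots]$.
2) The constant $\gamma$ is effective, but the induction in Theorem 3 makes $\gamma-2$ extremely small. A useful numerical value would require a more economical treatment of shared variables.
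3) Our argument gives no super-quadratic bound for majority when negations are allowed, since the pieces may then behave like parities.

## APPENDIX I
## PROOF OF *Lemma 2*

If $F$ has size at most $t$, one block suffices. Otherwise, put $\tau=t/2\ge1$, and call a node *big* if its subformula has more than $\tau$ leaves. The root is big and no leaf is big. There are three kinds of big nodes.

*No big child.* The subformula at such a node has at most $2\tau=t$ leaves, and we make it a block of type (a). Let $b$ be the number of these nodes.

*Two big children.* There are $b-1$ such nodes, and they become the gates of operation (c).

*Exactly one big child.* These nodes form maximal vertical paths. Each path sits directly above a distinct node of the first two kinds, so there are at most $2b-1$ paths. Every node on a path also has a child with at most $\tau$ leaves.

Walk up each path and collect its nodes, together with these small subformulas, into a segment. Close the segment as soon as it holds more than $\tau$ leaves, and then start a new one. Each segment is a context of size at most $2\tau=t$, whose hole is the big child of its lowest node. Each path leaves at most one segment unclosed.

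The blocks of type (a) and the closed segments have disjoint leaf sets, each of size greater than $\tau$. Together they number at most $L/\tau$. The unclosed segments number at most $2b-1\le2L/\tau$. The total is at most $3L/\tau=6L/t$. ∎

## APPENDIX II
## PROOF OF *Proposition 1*

Put $A=8\sqrt t$. We prove by induction that every formula $G$ built in the decomposition from $N_G$ blocks satisfies

$$I(G)\le A\,N_G^{1/3}\,V(G)^{2/3}. \tag{8}$$

Since $8\cdot(1/4)^{2/3}<4$, this proves the proposition. We use Hölder's inequality in the form

$$N_1^{1/3}w_1^{2/3}+N_2^{1/3}w_2^{2/3}\le(N_1+N_2)^{1/3}(w_1+w_2)^{2/3}. \tag{9}$$

*Operation (a).* Here (8) follows from Lemma 1.

*Operation (b).* Let $G=B[G']$, and write

$$z=\mathsf EG',\qquad u=\mathsf EB^0,\qquad v=\mathsf EB^1,\qquad\pi=v-u,$$

$$W=(1-z)\,u(1-u)+z\,v(1-v).$$

The variables of $B$ and $G'$ are disjoint, so

$$I(G)=\pi I(G')+(1-z)I(B^0)+zI(B^1),\qquad V(G)=\pi^2z(1-z)+W.$$

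By Lemma 1 and the concavity of $w\mapsto w^{2/3}$,

$$(1-z)I(B^0)+zI(B^1)\le5\sqrt t\,W^{2/3}\le A\,(W/2)^{2/3}.$$

The induction hypothesis and (9) now give

$$I(G)\le A\,(N_{G'}+1)^{1/3}\big(\pi^{3/2}z(1-z)+W/2\big)^{2/3}.$$

It remains to show that $(\pi^{3/2}-\pi^2)\,z(1-z)\le W/2$. Since $1-u\ge\pi$ and $v\ge\pi$,

$$W\ge z(1-z)\big[u(1-u)+v(1-v)\big]\ge z(1-z)\,\pi(u+1-v)=z(1-z)\,\pi(1-\pi).$$

On the other hand,

$$\pi^{3/2}-\pi^2=\pi(1-\pi)\,\frac{\sqrt\pi}{1+\sqrt\pi}\le\frac{\pi(1-\pi)}2.$$

This proves (8) for operation (b).

*Operation (c).* Let $G=G_1\wedge G_2$, with $u=\mathsf EG_1$ and $v=\mathsf EG_2$. By independence, $I(G)=vI(G_1)+uI(G_2)$ and $V(G)=uv(1-uv)$. The induction hypothesis and (9) give

$$I(G)\le A\,N_G^{1/3}\big(v^{3/2}u(1-u)+u^{3/2}v(1-v)\big)^{2/3}.$$

The expression in parentheses equals $uv\,(\sqrt u+\sqrt v)(1-\sqrt{uv})$. Because $(1-\sqrt u)(1-\sqrt v)\ge0$, we have $\sqrt u+\sqrt v\le1+\sqrt{uv}$. The expression is therefore at most $uv(1-uv)=V(G)$.

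For an OR gate, the same calculation applies with $u=1-\mathsf EG_1$ and $v=1-\mathsf EG_2$. ∎

## APPENDIX III
## PROOF OF *Lemma 3*

Let $\Delta_ig=g|_{x_i=1}-g|_{x_i=0}$. For a nonempty set $U$, let $\Delta_U$ be the composition of the operators $\Delta_i$ over $i\in U$. The function $\Delta_Ug$ depends only on the variables outside $U$, and Parseval's identity gives

$$\mathsf E(\Delta_Ug)^2=4^{|U|}\sum_{U'\supseteq U}\hat g(U')^2.$$

Suppose $U\subseteq D(x)$. Then $x_U=\mathbf 1$. By monotonicity, fixing the variables outside $U$ as in $x$ turns $g$ into the AND of the variables in $U$, so $\Delta_Ug(x)=1$. Hence

$$\mathsf P(U\subseteq D(x))\le2^{-|U|}\,\mathsf E(\Delta_Ug)^2=2^{|U|}\sum_{U'\supseteq U}\hat g(U')^2.$$

For $\lambda\ge0$, summing over $U$ gives

$$\mathsf E(1+\lambda)^\sigma=1+\sum_{U\ne\emptyset}\lambda^{|U|}\,\mathsf P(U\subseteq D(x))\le1+\sum_{U'}\hat g(U')^2\,e^{2\lambda|U'|}.$$

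Take $\lambda=e^{28p}-1$ and $\theta=1/(2C_0\sqrt s)$. Since $28p\le1$, we have $2\lambda\le112p=\theta$. By Fact 1,

$$\sum_{U'}\hat g(U')^2e^{\theta|U'|}\le1+\int_0^\infty\theta e^{\theta k}\sum_{|U'|>k}\hat g(U')^2\,dk\le1+C_0\int_0^\infty\theta e^{-\theta k}\,dk=1+C_0.$$

Therefore $\mathsf Ee^{28p\sigma}\le C_0+2$. ∎
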